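\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\old}{\mathrm{old}}

\title{Near optimal waists for hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed arithmetic hyperbolic $d$-manifold of simplest type has finite covers $M$ of arbitrarily large volume such that, for all $q<\frac{d-1}{2}$, every continuous map $M\to\R^q$ has a fiber of size at least $\vol(M)/(\log\vol(M))^C$. Up to the logarithmic factor this is best possible, and it shows that hyperbolic manifolds can be topological expanders in the sense of Gromov.

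The same lower bound holds for minimal submanifolds and for mod $2$ systoles in these codimensions. The examples come from random cyclic covers of very large degree, which we show have a near optimal relative spectral gap.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $d$. For $F\subset M$, write $U_r(F)$ for the open $r$-neighborhood of $F$. Following Gromov \cite{Gro03}, we measure a fiber $F$ of a continuous map $M\to\R^q$ by the volume of $U_r(F)$. The \emph{waist} of $M$ in codimension $q$ is the size of the largest fiber, minimized over all maps.

For $r=1$ the waist is at most $\vol(M)$. A sequence of manifolds of bounded geometry whose waists are comparable to their volumes is a family of topological expanders. When $q=1$ this follows from a uniform spectral gap, so congruence hyperbolic manifolds are examples. Whether hyperbolic manifolds can be expanders for $q\geq2$ is a question that goes back to Gromov's work on expanders and the topology of maps; see \cite{Gro10,GG,Guth}. We answer it up to a power of the logarithm, in all codimensions below $\frac{d-1}{2}$.

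Throughout, $\HH$ is a real or complex hyperbolic space of real dimension $d\geq4$, scaled so that its largest sectional curvature is $-1$. Its volume entropy is $h=d-1$ in the real case and $h=d$ in the complex case, and its Laplace spectrum is $[\frac{h^2}{4},\infty)$. A quotient of $\HH$ is \emph{arithmetic of simplest type} if it is defined, up to commensurability, by a quadratic or Hermitian form (see \S\ref{sec:arith}). Closed examples exist in every dimension. Call an integer $k$ \emph{admissible} if
\[
\tfrac h2+1<k\leq d-1 .
\]
Thus $d-q$ is admissible for $1\leq q<\frac{d-1}{2}$ in the real case, and for $1\le q<\frac d2-1$ in the complex case.

\begin{thm}\label{thm:waist}
Let $X$ be a closed real or complex hyperbolic manifold that is arithmetic of simplest type. There are a constant $C$ and connected finite covers $M_j\to X$, with $\vol(M_j)\to\infty$, such that the following holds. If $d-q$ is admissible, $f:M_j\to\R^q$ is continuous and $0<r\leq1$, then some $y\in\R^q$ satisfies
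\[
\vol\big(U_r(f^{-1}(y))\big)\geq r^q\,\frac{\vol(M_j)}{(\log\vol(M_j))^{C}} .
\]
\end{thm}

In particular, for each $q$ and each $d\geq2q+2$ there are closed real hyperbolic $d$-manifolds whose waist in codimension $q$ is $\vol^{1-o(1)}$. The same manifolds contain no small minimal submanifolds of low codimension. We write $\M$ for mass.

\begin{thm}\label{thm:minimal}
The constant $C$ and the covers $M_j$ can be chosen so that, for every admissible $k$:
\begin{enumerate}
\item Every closed minimal $k$-dimensional submanifold of $M_j$, and more generally every non-zero stationary integral $k$-varifold, has volume at least $\vol(M_j)/(\log\vol(M_j))^{C}$.
\item Every mod $2$ cycle $Z$ of dimension $k$ with $\M(Z)$ less than this quantity bounds a chain of mass at most $C\,\M(Z)$. Hence the same lower bound holds for the mod $2$ systole in dimension $k$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:minimal} fails for principal congruence covers of a real hyperbolic $X$, already for $k=d-1$. These contain totally geodesic hypersurfaces of volume about $\vol^{(d-1)/(d+1)}$. Our examples are instead random covers of congruence manifolds, and both theorems are deduced from a property of their spectrum.

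\begin{thm}\label{thm:gap}
Let $X$ be as in Theorem \ref{thm:waist} and let $\epsilon>0$. There are a manifold $X_0$ commensurable with $X$, a constant $C$, finite covers $X_j\to X_0$, and connected cyclic covers $Y_j\to X_j$ of prime degree $\ell_j\to\infty$, such that $\vol(X_j)\leq(\log\ell_j)^C$ and
\[
\spec(\Delta_{Y_j})\cap\Big[0,\tfrac{h^2}{4}-\epsilon\Big]=\spec(\Delta_{X_j})\cap\Big[0,\tfrac{h^2}{4}-\epsilon\Big],
\]
counting multiplicities.
\end{thm}

We do not prove a linear bound in Theorem \ref{thm:waist}. The logarithmic factor is the volume of $X_j$, and removing it in this way would require infinitely many covers as in Theorem \ref{thm:gap} over a single base. We also prove nothing about codimensions outside the admissible range.

\subsection{Prior work}

For real hyperbolic manifolds and $q\geq2$, the lower bounds on waists that we know of are powers of the volume with exponent less than one. Such bounds follow from the logarithmic injectivity radius of congruence covers and Anderson's monotonicity formula \cite{And}; compare \cite{GL}.

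Linear bounds are known in other geometries. Kaufman, Kazhdan and Lubotzky \cite{KKL} and Evra and Kaufman \cite{EK} built bounded degree simplicial complexes that are topological expanders, starting from Ramanujan complexes. Bader and Sauer \cite{BS} proved a linear waist inequality in codimension two for the covers of a manifold whose fundamental group has property (T). Fr\k{a}czyk and Lowe \cite{FL} proved linear bounds for minimal submanifolds and waists in low codimension for certain locally symmetric spaces, including octonionic hyperbolic manifolds. The idea of playing a monotonicity formula against a spectral gap, which we use in \S\ref{sec:minimal}, is theirs. These arguments rest on property (T), which real and complex hyperbolic lattices do not have.

Hide and Magee \cite{HM} discovered that random covers can supply a near optimal spectral gap. They treated non-compact surfaces, using the strong convergence theorem of Bordenave and Collins \cite{BC}. Closed surfaces were treated in \cite{LouM,MPvH}. In higher dimensions, Magee and Thomas \cite{MT} constructed strongly convergent unitary representations of cubulated hyperbolic groups, and these can be taken to have finite image \cite{GKMP}. This controls flat vector bundles, but not the whole new spectrum of a covering space. Congruence covers cannot serve as a substitute: in the real case the eigenvalue $d-2$ lies in their automorphic spectrum \cite{BLS}, and this is exactly the eigenvalue that a small hypersurface produces.

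For graphs, random signings with a near optimal gap were obtained by Mohanty, O'Donnell and Paredes \cite{MOP}. Expanding abelian lifts of exponentially large degree were found by Agarwal, Chandrasekaran, Kolla and Madan \cite{ACKM}. Panteleev and Kalachev \cite{PK} used them to build quantum codes whose distance is linear up to a logarithm, and our logarithmic loss has the same origin as theirs. Producing many cohomology classes as Hecke translates of a single class is an idea of Agol \cite{Agol} and Venkataramana \cite{Ven}.

\subsection{Overview of proof}

The lift to $\HH$ of a minimal $k$-dimensional submanifold has volume growth at least $e^{(k-1)R}$. If $k$ is admissible, this exceeds $e^{hR/2}$, which is essentially the norm of the operator $P_R$ that integrates over balls of radius $R$ in $\HH$. Suppose that $P_R$ has nearly this norm on the new functions of a cover $Y\to X_j$ of degree $\ell$. Then a minimal submanifold of $Y$ must correlate with functions lifted from $X_j$, and so its volume is at least $c\ell$. A variational argument turns this into a filling inequality, and Gromov's coning argument turns that into a waist inequality. These steps are in \S\S\ref{sec:minimal}--\ref{sec:waist}. To reach every admissible $k$ we need the gap to be near optimal.

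To prove Theorem \ref{thm:gap} we follow the scheme of \cite{HM}. We cut $\HH$ into fundamental domains for a fixed lattice $\Gamma$ and write the random operator as a finite sum
\[
\sum_{\gamma\in\Gamma}a_\gamma\otimes\rho(\gamma),
\]
where the $a_\gamma$ are deterministic Hilbert--Schmidt operators and only the representation $\rho$ is random. We then show that its norm is close to the norm of the corresponding operator on $\HH$. Since $\Gamma$ is not free, \cite{BC} is not available for the last step. We take $\rho$ to be induced from a random character, and estimate a very high moment.

This moment counts closed walks in an abelian cover of $X_j$. In \S\ref{sec:embedding} we map this cover to a Euclidean space, in such a way that short segments that are far apart have almost orthogonal images. Bessel's inequality then says that a vector of moderate length correlates with few segments. On the other hand, every short piece of a step of the walk correlates with the position before the step or with the position after it. In \S\ref{sec:operators} we combine these two facts, as in the proof of Haagerup's inequality \cite{Haa}, to gain the square root.

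In what follows $c$ and $C$ are positive constants that may change from line to line. They never depend on $j$, $\ell$, $R$, $L$ or $n$.

\section{Random covers}\label{sec:covers}

\subsection{The congruence tower}\label{sec:arith}

Let $\KK$ be a totally real number field with ring of integers $\mathcal O$. Let $\GG$ be the spin group of a quadratic form over $\KK$, or the special unitary group of a Hermitian form over a totally imaginary quadratic extension of $\KK$. We assume that the form is anisotropic, has signature $(d,1)$ or $(\frac d2,1)$ respectively at one real place, and is definite at the others. Let $G$ be the group of real points at the distinguished place. It acts on $\HH$, transitively on pairs of points at any given distance.

Fix an embedding of $\GG$ in a special linear group over $\KK$, and let $\Gamma(m)<G$ be the principal congruence subgroup of level $m$. For $m\geq3$ it is a torsion-free cocompact lattice. The closed manifolds of simplest type are those commensurable with some $\Gamma(m)\backslash\HH$.

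We use the following theorem of Millson \cite{Mil} (see also \cite{LiM}) in the real case and of Kazhdan \cite{Kaz} in the complex case: \emph{for some $m_0\geq3$ there is a non-zero homomorphism $\chi:\Gamma(m_0)\to\Z$.} We put
\[
\Gamma=\Gamma(m_0),\qquad X_0=\Gamma\backslash\HH .
\]
Fix $o\in\HH$ and let $D$ be the diameter of $X_0$. Write $|\gamma|=\dist(o,\gamma o)$ and $B_R=\{\gamma\in\Gamma:|\gamma|\leq R\}$, so that $\#B_R\leq Ce^{hR}$.

The next lemma is a standard case of the spectral gap for Hecke operators; compare \cite{COU}.

\begin{lem}\label{lem:hecke}
There are finitely many $g_i\in\GG(\KK)$, and weights $w_i>0$ with sum $1$, such that
\[
T\varphi(x)=\sum_iw_i\varphi(g_ix)
\]
defines an operator on $L^2(\Gamma\backslash G)$ whose norm on the functions of mean zero is some $\lambda_*<1$.
\end{lem}

\begin{proof}
Write $\Gamma=\GG(\KK)\cap K_f$, where $K_f=\prod_vK_v$ is compact and open in the finite adelic points. By strong approximation \cite[Thm.~7.12]{PR}, $L^2(\Gamma\backslash G)$ is the subspace of $L^2(\GG(\KK)\backslash\GG(\mathbb A))$ fixed by $K_f$ and by the compact real factors. Choose a finite place $v$ at which $\GG$ splits. By strong approximation again, only the constants are fixed by $\GG(\KK_v)$.

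Since $d\geq4$, the group $\GG(\KK_v)$ has rank at least two, so it has property (T) \cite{BHV}. Hence there is a compactly supported $K_v$-bi-invariant probability measure on $\GG(\KK_v)$ that acts with norm less than one on the orthogonal complement of the constants. Its support is a finite union of cosets of $K_v$. Writing their representatives as elements of $g_i^{-1}K_f$ with $g_i\in\GG(\KK)$ gives the formula for $T$.
\end{proof}

For a word $I=(i_1,\dots,i_j)$ put $g_I=g_{i_1}\cdots g_{i_j}$ and $w_I=w_{i_1}\cdots w_{i_j}$. Then $T^j\varphi(x)=\sum_Iw_I\varphi(g_Ix)$. Let $m_1$ be a common denominator of the entries of all the $g_i^{\pm1}$, and set
\[
\Gamma_j=\Gamma\big((m_0m_1^2)^j\big),\qquad X_j=\Gamma_j\backslash\HH\qquad(j\geq1).
\]
Then
\begin{equation}\label{eq:level}
g_I\Gamma_jg_I^{-1}\subset\Gamma\ \text{ for all words $I$ of length $j$},\qquad[\Gamma:\Gamma_j]\leq e^{Cj}.
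\end{equation}

\subsection{Construction}

By Hodge theory there is a harmonic function $u:\HH\to\R$ with $u(\gamma y)=u(y)+\chi(\gamma)$ for $\gamma\in\Gamma$. It is $C_u$-Lipschitz for some $C_u\geq1$, because $du$ descends to $X_0$.

Let $E_j$ be the space of real vectors indexed by the words of length $j$, with the norm $|z|^2=\sum_Iw_Iz_I^2$. Define
\[
\beta:\HH\to E_j,\quad\beta(y)=\big(u(g_Iy)\big)_I,\qquad\qquad
\mathbf c:\Gamma_j\to E_j,\quad\mathbf c(\gamma)=\big(\chi(g_I\gamma g_I^{-1})\big)_I .
\]
The map $\beta$ and each of its coordinates are $C_u$-Lipschitz. By \eqref{eq:level}, $\mathbf c$ is a well defined homomorphism with integer coordinates, and
\begin{equation}\label{eq:equivariance}
\beta(\gamma y)=\beta(y)+\mathbf c(\gamma)\qquad(\gamma\in\Gamma_j).
\end{equation}
Let $N$ be the kernel of $\mathbf c$.

Given a prime $\ell$, choose $\theta_I\in\Z/\ell$ independently and uniformly at random. The homomorphism
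\[
\Gamma_j\to\Z/\ell,\qquad\gamma\mapsto\theta\cdot\mathbf c(\gamma)=\sum_I\theta_I\mathbf c(\gamma)_I
\]
defines a random cyclic cover $Y_\theta=\Gamma_j\backslash(\HH\times\Z/\ell)$ of $X_j$.

\subsection{Function spaces}

For a finite cover $Y\to X'$, the space $L^2(Y)$ is the orthogonal sum of $L^2_\old(Y)$, the functions lifted from $X'$, and $L^2_\new(Y)$, the functions with sum zero on each fiber. Eigenvalues of the Laplacian on the second summand are called \emph{new}.

For a unitary character $\xi$ of $\Gamma_j$, let $L^2(X_j,\xi)$ be the space of locally square integrable functions on $\HH$ with $f(\gamma y)=\xi(\gamma)f(y)$, normed by integrating over $X_j$. Put $\xi_\theta(\gamma)=\exp(2\pi i\,\theta\cdot\mathbf c(\gamma)/\ell)$. Fourier expansion along the fibers gives
\begin{equation}\label{eq:fourier}
L^2_\new(Y_\theta)\cong\bigoplus_{t=1}^{\ell-1}L^2(X_j,\xi_{t\theta}).
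\end{equation}
Since $\ell$ is prime, each $t\theta$ has the same distribution as $\theta$.

On all these spaces we have the self-adjoint operator
\[
P_Rf(y)=\int_{B(y,R)}f ,
\]
where the ball is taken in $\HH$. It acts on a Laplace eigenfunction of eigenvalue $\lambda$ by the scalar $p_R(\lambda)=\int_{B(o,R)}\varphi_\lambda$, where $\varphi_\lambda$ is the spherical function.

We recall some facts from \cite[Ch.~IV]{Hel}. Fix $0<s\leq\frac h2$ and put $\lambda_s=\frac{h^2}{4}-s^2$. The function $\varphi_{\lambda_s}$ is positive and comparable to $e^{(s-h/2)r}$ at radius $r$. Also $\varphi_\lambda\geq\varphi_{\lambda_s}$ for $0\leq\lambda\leq\lambda_s$, and $|\varphi_\lambda|\leq\varphi_{\lambda_s}$ for $\lambda\geq\lambda_s$. Hence for $R\geq1$,
\begin{align}
p_R(\lambda)&\geq c_se^{(h/2+s)R}&&\text{if }0\leq\lambda\leq\lambda_s,\label{eq:plower}\\
|p_R(\lambda)|&\leq C_se^{(h/2+s)R}&&\text{if }\lambda\geq\lambda_s.\label{eq:pupper}
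\end{align}

\section{Geometry of the Hecke translates}\label{sec:embedding}

Give $\Gamma\backslash G$ its invariant probability measure. For $y,y'\in\HH$, the integral
\[
\int_{\Gamma\backslash G}\big(u(xy)-u(xy')\big)^2\,dx
\]
depends only on $r=\dist(y,y')$. We denote it by $\psi(r)$. Kernels of this kind go back to Faraut and Harzallah \cite{FH}.

\begin{lem}\label{lem:psi}
There are $a>0$ and $b\in\R$ such that $\psi(r)=ar+b+O(e^{-r})$.
\end{lem}

\begin{proof}
Let $e_0>0$ be the mean of $|du|^2$ over $X_0$. Since $u$ is harmonic, differentiation under the integral shows that the radial function $y\mapsto\psi(\dist(o,y))$ satisfies $\operatorname{div}\nabla\psi=2e_0$. Therefore
\[
\psi'(r)=\frac{2e_0}{J(r)}\int_0^rJ(t)\,dt ,
\]
where $J(r)=\sinh^{d-1}r$ in the real case and $J(r)=\sinh^{d-1}r\cosh r$ in the complex case. In both cases this gives $\psi'(r)=2e_0/h+O(e^{-r})$.
\end{proof}

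Define
\[
\mathrm{err}_j(t)=\sup\Big\{\,\big|\,|\beta(y)-\beta(y')|^2-\psi(\dist(y,y'))\,\big|\ :\ \dist(y,y')\leq t\,\Big\}.
\]

\begin{lem}\label{lem:equi}
There is $\delta>0$ such that $\mathrm{err}_j(t)\leq Ce^{-\delta j+Ct}$ for all $j\geq1$ and $t\geq0$.
\end{lem}

\begin{proof}
Write $y=xo$ and $y'=xgo$ with $x,g\in G$, and let $r=\dist(o,go)\leq t$. The function $\varphi_g(x)=(u(xo)-u(xgo))^2$ on $\Gamma\backslash G$ has mean $\psi(r)$, and
\[
|\beta(y)-\beta(y')|^2=T^j\varphi_g(x).
\]
So we must bound the supremum of $\omega=T^j\varphi_g-\psi(r)$.

Fix a left invariant metric on $G$. An element at distance $\tau\leq1$ from the identity moves $o$ and $go$ by at most $C\tau e^{Ct}$. Hence the supremum and the Lipschitz constant of $\varphi_g$ are at most $H=Ce^{Ct}$. The operator $T^j$ is an average of left translations, so the same bounds hold for $\omega$. By Lemma \ref{lem:hecke}, $\|\omega\|_2\leq\lambda_*^jH$.

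On a ball of radius $\|\omega\|_\infty/(2H)$ we have $|\omega|\geq\frac12\|\omega\|_\infty$. Since $\Gamma\backslash G$ is compact, it follows that
\[
c\,\|\omega\|_\infty^2\big(\|\omega\|_\infty/H\big)^{\dim G}\leq\|\omega\|_2^2\leq\lambda_*^{2j}H^2 .
\]
Thus $\|\omega\|_\infty\leq CH\lambda_*^{2j/(2+\dim G)}$.
\end{proof}

Consider points $y_1,\dots,y_4$ with mutual distances $r_{ii'}\leq t$. By polarization,
\begin{equation}\label{eq:polar}
\Big|\big\langle\beta(y_2)-\beta(y_1),\beta(y_4)-\beta(y_3)\big\rangle
-\tfrac12\big[\psi(r_{14})+\psi(r_{23})-\psi(r_{13})-\psi(r_{24})\big]\Big|\leq2\,\mathrm{err}_j(t).
\end{equation}
We now fix a constant $\Lambda\geq2D$ so large that
\begin{equation}\label{eq:Lambda}
a(\Lambda-2D)-2\sup_r|\psi(r)-ar|\geq4 .
\end{equation}

\begin{lem}\label{lem:orth}
If in addition $r_{12},r_{34}\leq3\Lambda$ and $r_{13}\geq6\Lambda+1$, then
\[
\big|\langle\beta(y_2)-\beta(y_1),\beta(y_4)-\beta(y_3)\rangle\big|\leq Ce^{-r_{13}}+2\,\mathrm{err}_j(t).
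\]
\end{lem}

\begin{proof}
The segments $[y_1,y_2]$ and $[y_3,y_4]$ are at distance at least $r_{13}-6\Lambda$. The curvature is at most $-1$, so from any point $y$ of the first segment the second subtends an angle of at most $3\Lambda/\sinh(r_{13}-6\Lambda)$. This angle bounds the gradient of $y\mapsto\dist(y,y_4)-\dist(y,y_3)$. Integrating along $[y_1,y_2]$ gives
\[
|r_{14}+r_{23}-r_{13}-r_{24}|\leq Ce^{-r_{13}} .
\]
Now apply Lemma \ref{lem:psi} and \eqref{eq:polar}.
\end{proof}

\section{Random operators}\label{sec:operators}

\subsection{Set up}

Let $F$ be the Dirichlet domain of $\Gamma$ centered at $o$. For a unitary character $\xi$ of $\Gamma_j$, let $V_\xi$ be the space of functions $v:\Gamma\to\C$ with $v(\gamma x)=\xi(\gamma)v(x)$ for $\gamma\in\Gamma_j$. The group $\Gamma$ acts unitarily on $V_\xi$ by $(\rho_\xi(\gamma)v)(x)=v(x\gamma)$, and
\begin{equation}\label{eq:character}
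\Tr\,\rho_\xi(\gamma)=\sum_{x\in\Gamma_j\backslash\Gamma,\ \ x\gamma x^{-1}\in\Gamma_j}\xi(x\gamma x^{-1}).
\end{equation}
Sending $f$ to the function $(y,x)\mapsto f(xy)$ identifies $L^2(X_j,\xi)$ with $L^2(F)\otimes V_\xi$. Under this identification,
\begin{equation}\label{eq:tensor}
P_R\cong\sum_{\gamma\in B_{R+2D}}a_\gamma\otimes\rho_\xi(\gamma),
\end{equation}
where $a_\gamma$ is the integral operator on $L^2(F)$ with kernel $\mathbf 1\{\dist(y,\gamma y')\leq R\}$. Each $a_\gamma$ has Hilbert--Schmidt norm at most $\vol(F)$.

\subsection{The operator on the abelian cover}

By \eqref{eq:equivariance}, $\beta(po)$ is well defined for $p\in N\backslash\Gamma$. Fix $z\in E_j$ and $R,L\geq2$, and let
\[
\Omega=\{\,p\in N\backslash\Gamma:|\beta(po)-z|\leq L\,\}.
\]
Let $\A$ be the symmetric operator on $\ell^2(\Omega)$ with entries $\A(p,p')=\#\{\gamma\in B_R:p\gamma=p'\}$. Throughout this subsection we assume that
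\begin{equation}\label{eq:small}
\mathrm{err}_j(2R+2D)\leq\frac1{8L^2}.
\end{equation}

\begin{prop}\label{prop:haagerup}
We have $\|\A\|\leq CRL^{2h+2}e^{hR/2}$, with $C$ independent of $z$.
\end{prop}

For $p\in\Omega$, let $S(p)$ be the union of $B_\Lambda$ with the set of $\sigma\in B_{R+D}$ for which there is $\sigma'\in B_{R+D}$ with
\begin{equation}\label{eq:marked}
\dist(\sigma o,\sigma'o)\leq3\Lambda,\qquad
\big|\big\langle\beta(po)-z,\ \beta(p\sigma'o)-\beta(p\sigma o)\big\rangle\big|\geq1 .
\end{equation}

\begin{lem}\label{lem:few}
For $p\in\Omega$ we have $\#S(p)\leq CL^{2h+2}$.
\end{lem}

\begin{proof}
Let $r=2\log L+C_0$, where $C_0$ is a large constant. Choose a maximal family $\sigma_1,\dots,\sigma_\nu$ in $S(p)\setminus B_\Lambda$ such that the points $\sigma_io$ are $r$-separated. For each $i$ choose $\sigma_i'$ as in \eqref{eq:marked}, and put $v_i=\pm(\beta(p\sigma_i'o)-\beta(p\sigma_io))$, with the sign that makes $\langle\beta(po)-z,v_i\rangle\geq1$.

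We have $|v_i|\leq3\Lambda C_u$. If $C_0$ is large enough, Lemma \ref{lem:orth} and \eqref{eq:small} give $|\langle v_i,v_{i'}\rangle|\leq1/(2L^2)$ for $i\neq i'$. Therefore
\[
\nu^2\leq\Big\langle\beta(po)-z,\sum_iv_i\Big\rangle^2\leq L^2\Big|\sum_iv_i\Big|^2\leq CL^2\nu+\frac{\nu^2}{2},
\]
and so $\nu\leq CL^2$. By maximality, $S(p)\setminus B_\Lambda$ is covered by the sets $\sigma_iB_r$. Each of them has at most $Ce^{hr}\leq CL^{2h}$ elements.
\end{proof}

\begin{lem}\label{lem:split}
Suppose that $\gamma\in B_R$ and that $p,p\gamma\in\Omega$. Then $\gamma=\sigma\tau^{-1}$ for some $\sigma\in S(p)$ and $\tau\in S(p\gamma)$ with $|\sigma|+|\tau|\leq R+2D$.
\end{lem}

\begin{proof}
If $\gamma\in S(p)$, take $\sigma=\gamma$ and $\tau=1$. Otherwise $|\gamma|>\Lambda$. Divide $[o,\gamma o]$ into equal pieces of length between $\Lambda$ and $2\Lambda$. Choose $\gamma_0=1,\gamma_1,\dots,\gamma_\nu=\gamma$ in $\Gamma$ so that $\gamma_io$ is within $D$ of the $i$th division point. All the $\gamma_i$ and $\gamma^{-1}\gamma_i$ lie in $B_{R+D}$, and $\dist(\gamma_io,\gamma_{i+1}o)\leq3\Lambda$.

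Put $v_i=\beta(p\gamma_{i+1}o)-\beta(p\gamma_io)$. In passing from $\gamma_io$ to $\gamma_{i+1}o$, the distance to $o$ increases by at least $\Lambda-2D$, and the distance to $\gamma o$ decreases by at least $\Lambda-2D$. So \eqref{eq:polar}, \eqref{eq:Lambda} and \eqref{eq:small} give
\begin{equation}\label{eq:progress}
\langle\beta(p\gamma o)-\beta(po),v_i\rangle\geq2\qquad(0\leq i<\nu).
\end{equation}
Since $\gamma_0\in S(p)$ and $\gamma_\nu\notin S(p)$, there is an $i$ with $\gamma_i\in S(p)$ and $\gamma_{i+1}\notin S(p)$. The second condition implies $|\langle\beta(po)-z,v_i\rangle|<1$. By \eqref{eq:progress} we then have $\langle\beta(p\gamma o)-z,v_i\rangle>1$. This is \eqref{eq:marked} for the point $p\gamma$ and the pair $\gamma^{-1}\gamma_i,\gamma^{-1}\gamma_{i+1}$. So we may take $\sigma=\gamma_i$ and $\tau=\gamma^{-1}\gamma_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:haagerup}]
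Let $f,f'\in\ell^2(\Omega)$ be non-negative. For $m\in N\backslash\Gamma$ and $t\in\R$ put
\[
f_t(m)=\sum f(m\sigma^{-1}),
\]
where the sum is over those $\sigma\in B_t$ with $m\sigma^{-1}\in\Omega$ and $\sigma\in S(m\sigma^{-1})$. Define $f'_t$ in the same way. By Cauchy--Schwarz and Lemma \ref{lem:few},
\[
\|f_t\|^2\leq\#B_t\sum_{p\in\Omega}\#S(p)\,f(p)^2\leq Ce^{ht}L^{2h+2}\|f\|^2 .
\]
For each pair $(p,\gamma)$ as in Lemma \ref{lem:split}, choose $\sigma$ and $\tau$ and put $m=p\sigma=p\gamma\tau$. The triple $(m,\sigma,\tau)$ determines $(p,\gamma)$. Sorting the pairs by the integer $t=\lceil|\sigma|\rceil$ gives
\begin{align*}
\langle f,\A f'\rangle=\sum_{p,\gamma}f(p)f'(p\gamma)
&\leq\sum_{0\leq t\leq R+2D+1}\langle f_t,f'_{R+2D+1-t}\rangle\\
&\leq CRL^{2h+2}e^{hR/2}\|f\|\,\|f'\| .\qedhere
\end{align*}
\end{proof}

\subsection{Probabilistic bounds}

\begin{prop}\label{prop:prob}
There is a constant $C_1$ with the following property. Let $R\geq2$, let $n$ be a positive integer, and put $L=2nC_u(R+2D)$. Suppose that $\ell>L$ and $\mathrm{err}_j(2R+6D)\leq1/(8L^2)$. Then, outside an event of probability at most $\ell\,[\Gamma:\Gamma_j]\,e^{-2n}$,
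\[
\|P_R\|_{L^2_\new(Y_\theta)}\leq C_1RL^{2h+2}e^{hR/2}.
\]
\end{prop}

\begin{proof}
Consider $P_R$ on $L^2(X_j,\xi_\theta)$. By \eqref{eq:tensor},
\[
\Tr\,P_R^{2n}=\sum_{\gamma_1,\dots,\gamma_{2n}\in B_{R+2D}}\Tr(a_{\gamma_1}\cdots a_{\gamma_{2n}})\,\Tr\,\rho_{\xi_\theta}(\gamma_1\cdots\gamma_{2n}).
\]
The first trace in each term has absolute value at most $\vol(F)^{2n}$.

For the second, put $\gamma=\gamma_1\cdots\gamma_{2n}$ and suppose that $x\gamma x^{-1}\in\Gamma_j$. By \eqref{eq:equivariance},
\[
\mathbf c(x\gamma x^{-1})=\beta(x\gamma o)-\beta(xo).
\]
The coordinates of this vector are integers of absolute value at most $L<\ell$. So the expectation of $\xi_\theta(x\gamma x^{-1})$ is $1$ if $x\gamma x^{-1}\in N$, and is $0$ otherwise. By \eqref{eq:character},
\[
\mathbb E\,\Tr\,P_R^{2n}\leq\vol(F)^{2n}\sum_{x\in\Gamma_j\backslash\Gamma}\#\big\{(\gamma_i)\in B_{R+2D}^{2n}:Nx\gamma_1\cdots\gamma_{2n}=Nx\big\}.
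\]
Fix $x$ and put $z=\beta(xo)$. Since $\beta$ is $C_u$-Lipschitz, every walk counted here stays in $\Omega$. The number of these walks is therefore a diagonal entry of $\A^{2n}$, where $\A$ is formed with $R+2D$ in place of $R$. Proposition \ref{prop:haagerup} gives
\[
\mathbb E\,\|P_R\|^{2n}\leq\mathbb E\,\Tr\,P_R^{2n}\leq[\Gamma:\Gamma_j]\,\big(CRL^{2h+2}e^{hR/2}\big)^{2n}.
\]
Now put $C_1=eC$ and apply Markov's inequality to each of the $\ell-1$ summands in \eqref{eq:fourier}.
\end{proof}

\section{Proof of Theorem \ref{thm:gap}}

Let $s=\min(\sqrt\epsilon,\frac h2)$. By Lemma \ref{lem:equi} there is $\kappa>0$ such that, with $R=\kappa j$,
\[
\mathrm{err}_j(2R+6D)\leq e^{-\delta j/2}
\]
for all large $j$. Fix $\alpha>0$ with $\alpha\leq\delta/5$ and $(2h+2)\alpha<s\kappa$. For large $j$ choose a prime $\ell=\ell_j$ with
\[
e^{\alpha j}\leq\log\ell\leq2e^{\alpha j},
\]
and let $n=\lceil\log(\ell\,[\Gamma:\Gamma_j])\rceil$. By \eqref{eq:level} we have $\vol(X_j)\leq(\log\ell_j)^C$ and $n\leq Ce^{\alpha j}$. So the number $L$ in Proposition \ref{prop:prob} is at most $Cje^{\alpha j}$.

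For large $j$ it follows that $L<\ell$ and $8L^2\leq e^{\delta j/2}$, and so Proposition \ref{prop:prob} applies. With probability at least $1-1/\ell$,
\[
\|P_R\|_{L^2_\new(Y_\theta)}\leq Cj^{2h+3}e^{(2h+2)\alpha j}e^{hR/2}.
\]
By the choice of $\alpha$, the right hand side is less than $c_se^{(h/2+s)R}$ for large $j$. Then \eqref{eq:plower} shows that $Y_\theta$ has no new eigenvalue in $[0,\frac{h^2}{4}-s^2]$. In particular $0$ is not a new eigenvalue, so $Y_\theta$ is connected. We take $Y_j$ to be any such $Y_\theta$, and discard finitely many $j$. \qed

\section{Minimal submanifolds}\label{sec:minimal}

We refer to \cite{Sim} for varifolds. Let $V$ be an integral $k$-varifold with weight measure $\mu$. We call $V$ \emph{$\eta$-stationary} if its first variation satisfies
\[
|\delta V(\zeta)|\leq\eta\int|\zeta|\,d\mu
\]
for all smooth compactly supported vector fields $\zeta$. This property is preserved by lifting to a cover, and by pushing forward under a finite covering map.

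\subsection{Growth}

The following is a form of Anderson's monotonicity formula \cite{And}.

\begin{lem}\label{lem:mono}
Let $V$ be an $\eta$-stationary integral $k$-varifold in $\HH$, with $\eta\leq d$. Then for all $x\in\HH$ and $t\geq1$,
\[
\mu(B(x,t))\geq c\,e^{(k-1-\eta)t}\mu(B(x,1)).
\]
Moreover, for $\mu$-almost every $x$ we have $\mu(B(x,t))\geq ct^k$ for all $t\leq1$. The constant $c$ depends only on $\HH$.
\end{lem}

\begin{proof}
Let $r$ be the distance to $x$. Since the curvature is at most $-1$, the Hessian of $\cosh r$ is at least $\cosh r$ times the metric. Let $g\geq0$ be a smooth non-increasing cutoff that is constant near $0$. The divergence of $\zeta=g(r)\nabla\cosh r$ along any $k$-plane is at least $kg\cosh r+g'\sinh r$. Hence
\[
k\int g\cosh r\,d\mu+\int g'\sinh r\,d\mu\leq\eta\int g\sinh r\,d\mu .
\]
Put $I(t)=\int_{B(x,t)}\cosh r\,d\mu$, and let $g$ approach the indicator function of $[0,t]$. We obtain $I'\geq(k\coth t-\eta)I$ in the sense of distributions. Thus $e^{\eta t}I(t)/\sinh^kt$ is non-decreasing.

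Both claims now follow from $\mu(B(x,t))\leq I(t)\leq\cosh(t)\,\mu(B(x,t))$. For the first, compare the radii $1$ and $t$. For the second, let the smaller radius tend to $0$ at a point where the density is at least one.
\end{proof}

\subsection{Volume}

\begin{prop}\label{prop:mass}
Let $k$ be admissible and let $s=\frac13(k-1-\frac h2)$. Let $X'$ be a finite cover of $X_0$, and let $Y\to X'$ be a cover of degree $\ell$ with no new eigenvalues below $\frac{h^2}{4}-s^2$. Then every non-zero $s$-stationary integral $k$-varifold in $Y$ has mass at least $c\ell$, where $c>0$ depends only on $X_0$.
\end{prop}

\begin{proof}
Let $\mu$ be the weight measure and $\tilde\mu$ its lift to $\HH$. The function $f(x)=\tilde\mu(B(x,1))$ descends to a bounded non-negative function on $Y$, and $\|f\|_{L^2}\neq0$. For $R\geq2$, Fubini's theorem and Lemma \ref{lem:mono} give the pointwise bound
\[
P_Rf(x)\geq\vol(B(o,1))\,\tilde\mu(B(x,R-1))\geq c_1e^{(h/2+2s)R}f(x).
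\]
Write $f=f_\old+f_\new$. The operator $P_R$ preserves this decomposition and has norm at most $\vol(B(o,R))$. By \eqref{eq:pupper},
\[
c_1e^{(h/2+2s)R}\|f\|^2\leq\langle P_Rf,f\rangle\leq\vol(B(o,R))\,\|f_\old\|^2+C_se^{(h/2+s)R}\|f\|^2 .
\]
Fix $R\geq2$ with $c_1e^{sR}\geq2C_s$. We conclude that $\|f_\old\|^2\geq c_2\|f\|^2$, where $c_2>0$ depends only on $\HH$ and $k$.

Let $\nu$ be the largest number of points in one fiber of $Y\to X'$ at which $f$ is positive. The function $f_\old$ is the average of $f$ over fibers, so Cauchy--Schwarz gives $\|f_\old\|^2\leq(\nu/\ell)\|f\|^2$. Hence $\nu\geq c_2\ell$.

Let $x_1,\dots,x_\nu$ be such points in one fiber. The injectivity radii of $X'$ and $Y$ are at least that of $X_0$. So the second part of Lemma \ref{lem:mono} shows that the ball of radius $2$ about each $x_i$ in $Y$ has $\mu$-measure at least $c$. For the same reason, each point of $Y$ lies in at most $C$ of these balls. Therefore $\mu(Y)\geq c\nu/C$.
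\end{proof}

\subsection{Filling}

From now on, chains are flat chains mod $2$ of finite mass. We use the following facts from \cite{Fle} and \cite[4.2.26]{Fed}. Such chains are rectifiable, and mass is lower semicontinuous in the flat topology. In a closed manifold, a sequence of chains with bounded mass and bounded boundary mass has a convergent subsequence. In a closed connected $d$-manifold $M$, the only $d$-cycles are $0$ and $[M]$.

\begin{lem}\label{lem:fill}
Let $M$ be a closed Riemannian manifold and let $\eta>0$. Suppose that every non-zero $\eta$-stationary integral $k$-varifold in $M$ has mass at least $m$. Then every $k$-cycle $Z$ with $\M(Z)<m$ bounds a chain of mass at most $\M(Z)/\eta$.
\end{lem}

\begin{proof}
Consider the functional
\[
S\mapsto\M(Z+\partial S)+\eta\,\M(S)
\]
on $(k+1)$-chains. Its value at $S=0$ is $\M(Z)$, so along a minimizing sequence both $\M(S)$ and $\M(\partial S)$ are bounded. Let $S$ be a minimizer and put $Z'=Z+\partial S$. Let $V$ be the multiplicity one varifold of $Z'$, with weight $\mu$.

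Let $\phi_t$ be the flow of a vector field $\zeta$. By the homotopy formula, $(\phi_t)_\#Z'=Z'+\partial H_t$ with $\M(H_t)\leq|t|\int|\zeta|\,d\mu+O(t^2)$. Comparing $S$ with $S+H_t$ gives
\[
\M((\phi_t)_\#Z')\geq\M(Z')-\eta|t|\int|\zeta|\,d\mu-O(t^2)
\]
for both signs of $t$. So $V$ is $\eta$-stationary. Its mass is at most $\M(Z)<m$, and therefore $Z'=0$. Thus $\partial S=Z$ and $\eta\,\M(S)\leq\M(Z)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:minimal}}

Let $\eta$ be the least value of $\frac13(k-1-\frac h2)$ over admissible $k$. Apply Theorem \ref{thm:gap} with $\epsilon=\eta^2$. Fix a common finite cover of $X$ and $X_0$, and let $M_j$ be a connected component of its fiber product with $Y_j$ over $X_0$. Then $M_j$ covers $X$, and it covers $Y_j$ with bounded degree. Hence
\begin{equation}\label{eq:volume}
c\,\ell_j\leq\vol(M_j)\leq C\ell_j(\log\ell_j)^C .
\end{equation}
Let $k$ be admissible. Pushing forward to $Y_j$ preserves mass, so by Proposition \ref{prop:mass} every non-zero $\eta$-stationary integral $k$-varifold in $M_j$ has mass at least $c_0\ell_j$. Here $c_0>0$ does not depend on $j$. By Lemma \ref{lem:fill}:
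\begin{equation}\label{eq:filling}
\text{every $k$-cycle $Z$ in $M_j$ with $\M(Z)<c_0\ell_j$ bounds a chain of mass at most $\M(Z)/\eta$.}
\end{equation}
Both parts of the theorem now follow from \eqref{eq:volume}, after increasing $C$ and discarding finitely many $j$. \qed

\section{Proof of Theorem \ref{thm:waist}}\label{sec:waist}

We use Gromov's coning argument \cite{Gro10}; see also \cite{DKW}. Let $M=M_j$ be as above, and decrease $c_0$ so that $c_0\ell_j\leq\vol(M_j)$ for all $j$. Given $f:M\to\R^q$ and $0<r\leq1$, put
\[
W=\sup_y\ \vol\big(U_r(f^{-1}(y))\big).
\]
By \eqref{eq:volume} it is enough to prove that $W\geq c\,r^q\ell_j$, with $c$ independent of $j$, $f$ and $r$. All coefficients below are in $\Z/2$.

\emph{Step 1: a triangulation at scale $r$.} Fix a smooth triangulation of $X$. Its iterated standard subdivisions \cite[App.~II]{Whi} have simplices of uniformly bounded shape. Lifting a suitable one to $M$, we obtain a triangulation $\Sigma$ with the following properties. Every simplex has diameter at most $r/2$, every $d$-simplex has volume at least $cr^d$, and the dual cell of every $i$-simplex has mass at most $Cr^{d-i}$.

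Sending a simplex to its dual cell defines a map $\mathcal D$ from $i$-cochains of $\Sigma$ to $(d-i)$-chains in $M$. It satisfies $\partial\mathcal D=\mathcal D\delta$ and $\mathcal D(\mathbf 1)=[M]$. Here $\delta$ denotes the coboundary and $\mathbf 1$ the constant $0$-cochain.

\emph{Step 2: chains near the fibers.} Choose a cube in $\R^q$ containing $f(M)$. By compactness, each point $y$ has a neighborhood whose preimage lies in $U_{r/2}(f^{-1}(y))$. Let $\varepsilon>0$ be a Lebesgue number for this cover of the cube. Triangulate the cube by a complex $K$ of mesh less than $\varepsilon/3$, in which the number of simplices containing any vertex is bounded in terms of $q$.

Let $g$ be a simplicial approximation of $f$, defined on a subdivision of $\Sigma$. Subdivision followed by $g$ is a chain map from $\Sigma$ to $K$. Let $g^\#$ be its dual, and put $\Phi=\mathcal Dg^\#$. Then
\[
\partial\Phi=\Phi\delta,\qquad\Phi(\mathbf 1)=[M].
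\]
Identify each $i$-simplex $\tau$ of $K$ with its indicator cochain. Every simplex in the support of $g^\#\tau$ contains a point $x$ with $g(x)\in\tau$, and then $f(x)$ is within $\varepsilon/3$ of $\tau$. So all these simplices meet $U_{r/2}(f^{-1}(y))$ for a single $y$ that depends only on $\tau$. The $d$-simplices containing them lie in $U_r(f^{-1}(y))$, and hence there are at most $Cr^{-d}W$ of them. Since $i\leq q$ and $r\leq1$,
\begin{equation}\label{eq:Phi}
\M(\Phi(\tau))\leq Cr^{-i}W\leq Cr^{-q}W .
\end{equation}

\emph{Step 3: coning.} Suppose that $r^{-q}W<c\,\ell_j$, where $c$ is a sufficiently small constant. By downward induction on $i=q,\dots,1$, we construct for each $i$-simplex $\tau$ of $K$ a $(d-i+1)$-chain $S(\tau)$ with
\[
\partial S(\tau)=\Phi(\tau)+S(\delta\tau),\qquad\M(S(\tau))\leq C_ir^{-q}W .
\]
Here $S$ is extended linearly to cochains, and $\delta\tau=0$ when $i=q$.

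Suppose that $S$ has been defined in degrees greater than $i$. The chain $Z(\tau)=\Phi(\tau)+S(\delta\tau)$ is a cycle, because
\[
\partial Z(\tau)=\Phi(\delta\tau)+\Phi(\delta\tau)+S(\delta\delta\tau)=0 .
\]
The cochain $\delta\tau$ has a bounded number of terms. So by \eqref{eq:Phi} and the induction hypothesis, $\M(Z(\tau))\leq Cr^{-q}W$. This is less than $c_0\ell_j$ if $c$ is small enough. The dimension $d-i$ is admissible, so \eqref{eq:filling} provides $S(\tau)$.

Finally, let $v$ be a vertex of $K$. By the same computation, $Z(v)=\Phi(v)+S(\delta v)$ is a $d$-cycle of mass less than $c_0\ell_j\leq\vol(M)$. Since $M$ is connected, $Z(v)=0$. Summing over all vertices gives
\[
0=\Phi(\mathbf 1)+S(\delta\mathbf 1)=[M],
\]
which is a contradiction. Hence $W\geq c\,r^q\ell_j$. \qed

\end{document}
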